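\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label={\rm(\thethm.\alph*)}, ref={\rm\thethm.\alph*}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\newenvironment{say}[1]{\begin{para}\textbf{#1.}}{\end{para}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{thm}

\newcommand{\cO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\simq}{\sim_{\QQ}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Disc}{Disc}

\title{The canonical bundle formula and wild ramification}
\author{Claude}
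\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 14G17; 14D06, 14J30}
\keywords{Canonical bundle formula, moduli part, wild ramification, log canonical center}

\begin{document}

\begin{abstract}
We show that the Kawamata--Ambro canonical bundle formula fails for 3-folds in every positive and mixed characteristic, even if the generic fiber is smooth. The reason is that, over a base of dimension at least 2, a moduli part that descends must commute with all separable base changes. In every positive characteristic, we also construct smooth 3-folds whose canonical models are not log canonical, and 4-fold pairs whose minimal log canonical centers are cuspidal curves.
\end{abstract}

\maketitle

The canonical bundle formula describes an \emph{lc-trivial fibration} $f\colon (X,\Delta)\to Z$ in terms of its base. Here $X,Z$ are normal and projective, the generic fiber is geometrically integral, $\Delta$ is a $\QQ$-divisor (not necessarily effective), $(X,\Delta)$ is log canonical over the generic point of $Z$, and $K_X+\Delta\simq f^*L$ for some $\QQ$-Cartier $L$.

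A \emph{model} of $Z$ is a projective, birational morphism $\mu\colon Z'\to Z$ with $Z'$ normal. For a prime divisor $D\subset Z'$, let $t_D$ be the log canonical threshold of the preimage of $D$, computed over the generic point of $D$ on a crepant model of $(X,\Delta)$ that maps to $Z'$. The \emph{moduli part} is the collection of the divisors $M_{Z'}$ defined by
$$
\mu^*L=K_{Z'}+\textstyle\sum_D(1-t_D)D+M_{Z'}.
$$
It \emph{descends} to $Z'$ if $M_{Z'}$ is $\QQ$-Cartier and $M_{Z''}$ is its pull-back for every higher model $Z''\to Z'$.

In characteristic 0, if $\Delta$ is effective on the generic fiber, then the moduli part descends to some model and is nef there \cite{Kaw,Amb04,FG14}. It is even semiample, as conjectured in \cite{PS} and proved in \cite{BFMT}. In characteristic $p$, one should at least assume that the \emph{geometric} generic fiber is log canonical; see \cite[Example~3.5]{Wit}. We show that this is not enough.

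Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $R$ is a complete discrete valuation ring of characteristic 0 with residue field $k$ that contains a primitive $p$th root of unity $\zeta$. Varieties over $R$ are assumed flat, and dimension always means Krull dimension.

\begin{thm}\label{main.thm}
Both over $k$ and over $R$, there are flat, lc-trivial fibrations $f\colon (X,\Delta)\to Z$, with $X$ and $Z$ smooth of dimensions $3$ and $2$, such that the moduli part does not descend to any model, and $M_{Z'}$ is not nef for every sufficiently high regular model $Z'$. There are examples of each of the following kinds.
\begin{enumerate}
\item\label{main.a} $\Delta=0$ and the geometric generic fiber is an elliptic curve, which is ordinary if we work over $k$.
\item\label{main.b} $f$ is a $\PP^1$-bundle, $\Delta$ is effective with simple normal crossing support, and both $(X,\Delta)$ and its geometric generic fiber are klt.
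\end{enumerate}
In case \eqref{main.a}, the moduli part keeps both properties after every finite base change whose separable degree is prime to $p$.
\end{thm}

\begin{rem}
The formula is stated as \cite[Conjecture~3.2]{Jia}, where the failure for bad fibers is also noted. For good fibers, there are several positive results.

If $Z$ is a curve, then descent is automatic. Nefness is proved in \cite{Ben} for $\QQ$-factorial, dlt 3-folds with log canonical general fibers when $p>5$, and conditionally in higher dimensions. If the geometric generic fiber is a smooth curve with log canonical boundary, or if the generic fiber is $F$-split, then a weak form holds: $L-K_Z$ is $\QQ$-linearly equivalent to an effective divisor; see \cite{CTX,DS,Wit}.

For 3-folds fibered in rational curves, the formula holds once $p$ is large compared with the coefficients of $\Delta$; see \cite{DH} and \cite[Theorem~3.3]{Jia}. By \eqref{main.b}, such a bound cannot be replaced by assuming that the geometric generic fiber is klt.
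\end{rem}

One might hope that a different splitting of $L-K_Z$ works better. However, the main consequences of the formula also fail. In characteristic 0, if $(X,\Delta)$ is klt with $\Delta\geq 0$, then $(Z,\Delta_Z)$ is klt for some $\Delta_Z\geq 0$ \cite{Amb05}. Up to truncation, the canonical ring of a smooth variety of positive Kodaira dimension is that of a klt pair of general type \cite{FM}. Minimal log canonical centers are normal with rational singularities \cite{Kaw,FG12}.

\begin{thm}\label{can.thm}
There is a smooth, projective $3$-fold $X$ over $k$ with $K_X$ semiample, whose canonical model $Z$ is a surface with a non-rational singular point, such that $(Z,\Delta_Z)$ is not log canonical for any $\Delta_Z\geq 0$. The canonical ring of $X$ has no truncation in common with the canonical ring of a projective, log canonical pair of general type.
\end{thm}

\begin{thm}\label{center.thm}
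Each of the following is the unique minimal log canonical center of a log canonical pair $(W,\Delta_W)$ over $k$, with $\Delta_W$ reduced.
\begin{enumerate}
\item\label{center.a} The surface $Z$ of Theorem~\ref{can.thm}; here $\dim W=4$.
\item\label{center.b} The cuspidal curve $\Spec k[t^p,t^a]$, for any $a\geq 2$ prime to $p$; again $\dim W=4$.
\item\label{center.c} Any positive-dimensional, affine variety $V$ that admits a finite, universal homeomorphism $V'\to V$ with $V'$ smooth.
\end{enumerate}
\end{thm}

\begin{rem}
Minimal log canonical centers of 3-folds are normal for $p>5$ by \cite{AP}, so the dimension in \eqref{center.b} is the smallest possible for these primes. Non-normal plt centers were found in \cite{CT} for $p=2$, and in \cite{Ber} in dimensions that grow with $p$. In every characteristic, \cite{Kol23} gives 4-folds with a log canonical center that is not weakly normal, but that center is not minimal. Mori fiber spaces with klt total space and non-klt base are constructed in \cite{Tan20} for $p=2,3$.
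\end{rem}

The examples are built from familiar objects. Dividing a product by a group that acts on an elliptic curve by translations is the classical way to get wild fibers; see \cite{KU,Bri}. Over $k$, the 3-fold in \eqref{main.a} compactifies the family of elliptic ruled surfaces used in \cite{Kol23}. The singularities in Theorem~\ref{can.thm} are wild quotients of the kind studied in \cite{IS,Lor}. We pass from a fibration to a log canonical center by the cone construction, as in \cite{Kol23,ABP}.

What makes Theorem~\ref{main.thm} work is the next result, which holds in any relative dimension. The moduli part \emph{commutes} with a finite base change if the moduli part of the new fibration is the pull-back of the old one, on all models; see \eqref{commute.eq}.

\begin{thm}\label{bc.thm}
Let $f\colon (X,\Delta)\to Z$ be an lc-trivial fibration over $k$ or $R$, with $\dim Z\geq 2$. Assume that the moduli part fails to commute with some finite, separable base change. Then
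\begin{enumerate}
\item\label{bc.a} the moduli part does not descend to any model, and
\item\label{bc.b} if $\dim Z=2$, then $M_{Z'}$ is not nef for every sufficiently high regular model $Z'$.
\end{enumerate}
\end{thm}

Here we take for granted that the $M_{Z'}$ are divisors, that is, the $t_D$ are finite and almost all equal to 1; otherwise there is nothing to prove. This holds if the generic fiber is a smooth curve and its boundary is \'etale over the base, as in all our applications.

\begin{proof}[Proof of Theorem~\ref{main.thm}]
In Paragraphs~\ref{ell.say} and \ref{conic.say} we construct fibrations as in \eqref{main.a} and \eqref{main.b} whose moduli parts do not commute with a cyclic base change of degree $p$. For \eqref{main.a}, we check that this remains so after any base change of separable degree prime to $p$. Now apply Theorem~\ref{bc.thm}.
\end{proof}

For genus 1 fibrations we get a complete answer: descent is equivalent to Kodaira's formula, with no wild correction term at any divisor over $Z$.

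\begin{cor}\label{kod.cor}
Let $f\colon (X,\Delta)\to Z$ be an lc-trivial fibration over $k$ or $R$, with $\dim Z\geq 2$. Assume that $\Delta$ is vertical and the generic fiber is a smooth curve of genus $1$. Then the moduli part descends to some model if and only if $12M_{Z'}\simq j^*\cO_{\PP^1}(1)$ for every model $Z'$ on which the $j$-invariant is a morphism.
\end{cor}

\begin{ques}
Assume that the geometric generic fiber is a log canonical pair with effective boundary, and that the moduli part commutes with all separable base changes. Does it descend?
\end{ques}

We first express the moduli part in terms of valuations and prove Theorem~\ref{bc.thm}, using three lemmas that are given at the end. The examples follow.

\begin{say}{Weights}\label{wt.say}
Let $K\subset K(X)$ be the function fields of $Z$ and $X$. A \emph{divisor} of such a field is the valuation, with value group $\ZZ$, given by a prime divisor on some model.

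Choose a rational $r$-canonical form $\Omega$ on $X$ such that $\ddiv\Omega+r\Delta=rf^*L$, and a rational volume form $\eta$ on $Z$. We use $\eta$ to define $K_{Z'}$ on every model. Write $\Omega=\omega\otimes\eta^r$, where $\omega$ is an $r$-canonical form on the generic fiber.

Let $w$ be a divisor of $K(X)$ that lies over a divisor $v$ of $K$, with ramification index $e(w/v)$. Then $\cO_v\to\cO_w$ is a flat, local complete intersection. Let $\ord_w\omega$ be the order of $\omega$ as a rational section of the $r$th power of its relative dualizing sheaf. Set
\begin{equation}\label{wt.eq}
\wt(w):=\frac{1+\frac1r\ord_w\omega}{e(w/v)}-1
\qquad\text{and}\qquad
m(v):=\inf_{w\mid v}\wt(w).
\end{equation}
Up to normalization, this is the weight function of \cite{MN}.

The log discrepancy of $w$ with respect to $(X,\Delta)$ is
$$
1+\tfrac1r\ord_w\omega+e(w/v)\bigl(\ord_v\eta-v(L)\bigr).
$$
Dividing by $e(w/v)$ and taking the infimum gives $t_v=m(v)+1+\ord_v\eta-v(L)$. Thus \emph{$m(v)$ is the coefficient of the moduli part at $v$.} If the generic fiber has a proper, regular model over $\cO_v$ on which the special fiber and $\ddiv\omega$ together have normal crossing support, then the infimum is attained at a component of the special fiber; see \cite[Section~2.1]{Kol13}.

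The generic fiber of $(X,\Delta)$ determines $\omega$ up to powers and factors from $K^*$. These change the moduli part only by a $\QQ$-principal divisor, so we are free to choose $\omega$.

For any finite extension $K'/K$, we can pull back $\omega$, and \eqref{wt.eq} defines $m(v')$ for the divisors $v'$ of $K'$. This is the moduli part after base change. Commuting with the base change means that
\begin{equation}\label{commute.eq}
m(v')=e(v'/v)\,m(v)\qquad\text{for all } v'\mid v.
\end{equation}
\end{say}

\begin{say}{The logarithmic different}\label{diff.say}
Let $K'/K$ be Galois, $v'\mid v$ divisors, and $H$ the stabilizer of $v'$ in the Galois group. Write $e=e(v'/v)$, and let $d=d(v'/v)$ be the exponent of the different. Set $\delta(v'/v):=d-e+1$. By \cite[III, Proposition~7]{Ser}, the trace $\Tr_H=\sum_{\sigma\in H}\sigma$ maps the $n$th power of the maximal ideal of $\cO_{v'}$ onto the $\lfloor (n+d)/e\rfloor$th power of the maximal ideal of $\cO_{v'}^H$. Therefore
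\begin{equation}\label{trace.eq}
\delta(v'/v)=\min_{0\neq x\in K'}\bigl(v'(\Tr_Hx)-v'(x)\bigr)\geq 0.
\end{equation}
This is the depth of ramification of \cite{Hyo}.

Taking $x=1$ shows that $\delta(v'/v)=0$ if $H$ is trivial or the residue characteristic is 0. Next assume that the residue characteristic is $p$ and $H\cong\ZZ/p$ acts trivially on the residue field. Then $H$ acts trivially on all graded pieces of the valuation, so the trace is zero on them. Thus $\delta(v'/v)>0$.
\end{say}

\begin{proof}[Proof of Theorem~\ref{bc.thm}]
If \eqref{commute.eq} holds for all Galois extensions of $K$, then it holds for all separable ones. Indeed, let $K\subset K_1\subset K'$ with $K'/K$ Galois, and let $v'\mid v_1\mid v$. Formula \eqref{wt.bc.eq} below holds for any separable extension, and $\delta$ is additive in towers, so this follows from the last assertion of Lemma~\ref{bc.lem}.

By Lemma~\ref{bc.lem}, we thus have a Galois extension $K'/K$ with group $G$ and divisors $v'\mid v$ such that $m(v')<e\cdot m(v)$, where $e=e(v'/v)$. The same lemma shows that $\delta(v'/v)>0$, so $v'$ has residue characteristic $p$. Choose $w'\mid v'$ such that
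$$
\wt(w')=e\cdot m(v)-c\quad\text{for some } c>0.
$$

Let $Z_1$ be any model on which $v$ is a prime divisor, $\pi\colon Y_1\to Z_1$ its normalization in $K'$, and $D\subset Y_1$ the divisor of $v'$. Set $P:=\pi^*M_{Z_1}$. Its coefficient along $D$ is $e\cdot m(v)$.

For a general closed point $y\in D$, Lemma~\ref{free.lem} gives a divisor $v_y$ of $K'$, centered at $y$, such that $v_y(D)=1$ and the stabilizer of $v_y$ in $G$ is trivial. Let $u_y$ be its restriction to $K$. Then $e(v_y/u_y)=1$ and $\delta(v_y/u_y)=0$, hence $m(u_y)=m(v_y)$ by Lemma~\ref{bc.lem}. Also, $m(v_y)\leq\wt(w')$ by Lemma~\ref{usc.lem}. Near $y$, the divisor $P$ equals $e\cdot m(v)D$. Therefore
\begin{equation}\label{drop.eq}
m(u_y)\leq v_y(P)-c\quad\text{for general } y\in D.
\tag{\ref{bc.thm}.1}
\end{equation}

If the moduli part descends to some model, then we can choose $Z_1$ such that it descends to $Z_1$. Then $m(u_y)=u_y(M_{Z_1})=v_y(P)$, which contradicts \eqref{drop.eq}. This proves \eqref{bc.a}.

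For \eqref{bc.b}, take $Z_1$ regular. Now $D$ is a projective curve over $k$, and $v_y$ is given by a blow-up with weights $(1,n)$, where $n$ does not depend on $y$. Let $\nu\colon Y_2\to Y_1$ be this weighted blow-up at $\ell$ general points of $D$, with exceptional curves $F_1,\dots,F_\ell$. The birational transform $\tilde D$ of $D$ satisfies $(F_i\cdot\tilde D)=1/n$.

There is a model of $Z_1$ whose normalization in $K'$ dominates $Y_2$: take a $G$-equivariant model that dominates $Y_2$ and divide by $G$. Let $Z'$ be any higher regular model, and assume that $M_{Z'}$ is nef. Pull it back to the normalization of $Z'$ in $K'$, and then push it forward to $Y_2$. Since we are on surfaces, the result is nef. By \eqref{drop.eq}, it has the form $\nu^*P-\sum_i c_iF_i$ with $c_i\geq c$. Intersecting with $\tilde D$ gives
$$
0\leq (P\cdot D)-\ell c/n,
$$
which is false if $\ell$ was chosen large enough.
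\end{proof}

\begin{proof}[Proof of Corollary~\ref{kod.cor}]
Take $\omega$ to be a regular 1-form on the generic fiber. Let $\Disc\in K^*$ be the discriminant of the Jacobian with respect to $\omega$.

Fix a prime $\ell\geq 3$ different from $p$. Choose a Galois extension $K'/K$ over which the generic fiber has a point and the $\ell$-torsion of the Jacobian is rational. By \cite[IX, Proposition~4.7]{SGA7}, we have semi-stable reduction at every divisor $v'$ of $K'$. So the minimal regular model over $\cO_{v'}$ has a reduced, nodal special fiber. Its dualizing sheaf is generated by a form $\omega_0$ whose discriminant has valuation $\max\{0,-v'(j)\}$. If $\omega=g\omega_0$, then $m(v')=v'(g)$, and the discriminant is multiplied by $g^{-12}$. Thus
$$
12\,m(v')=\max\{0,-v'(j)\}-v'(\Disc).
$$
If the moduli part descends, then the same formula holds for all divisors of $K$ by Theorem~\ref{bc.thm}. Hence $12M_{Z'}\simq j^*\cO_{\PP^1}(1)$.

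Conversely, assume that $12M_{Z'}-j^*(\infty)$ is $\QQ$-principal for every model on which $j$ is a morphism. A $\QQ$-principal divisor is the pull-back of its birational push-forward, so the moduli part descends to any such model.
\end{proof}

\begin{say}{Twisted products}\label{twist.say}
Let $A$ be an abelian scheme over $k$ or $R$, and $G\subset A$ a finite subgroup scheme that is constant or, over $k$, infinitesimal. Let $G$ act on a smooth, quasi-projective variety $Y$, and on $A$ by translations. We get
$$
f\colon X:=(A\times Y)/G\longrightarrow Z:=Y/G.
$$
The action on $A\times Y$ is free. After the flat base change $A\to A/G$, the map $X\to A/G$ becomes the projection $A\times Y\to A$. So $X$ is smooth, and $\omega_X$ and $\omega_Y$ have the same pull-back to $A\times Y$. Since $X\to (A/G)\times Z$ is finite, $f$ is projective. Taking invariants shows that $f_*\cO_X=\cO_Z$.

A power of $\omega_Y$ is pulled back from $Z$; use the norm if $G$ is constant and the Frobenius if $G$ is infinitesimal. Pull-back along $A\times Y\to X$ is injective on line bundles modulo torsion. Hence $K_X\simq f^*L$ for some $L$ whose pull-back to $Y$ is $\QQ$-linearly equivalent to $K_Y$.

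We mostly use $G=\ZZ/p$ inside an elliptic curve $E$. Over $k$, any ordinary $E$ works. Over $R$, lift an ordinary curve and divide by the connected part of its $p$-torsion.
\end{say}

\begin{say}{Construction of (\ref{main.a})}\label{ell.say}
We define $\PP^1$-bundles $Y,Z$ over a 1-dimensional base $\Sigma$, a closed point $0\in\Sigma$, and an action of $G=\langle\sigma\rangle\cong\ZZ/p$ on $Y$ with quotient $\pi\colon Y\to Z$.

Over $k$, set $\Sigma=\PP^1$, and let $s$ be a section of $\cO(1)$ that vanishes at $0$. Let $Y$ and $Z$ be the fiberwise completions of the total spaces of $\cO(1)$ and $\cO(p)$. In a fiber coordinate $t$, set
$$
\sigma(t)=t+s\quad\text{and}\quad\pi(t)=t^p-s^{p-1}t.
$$
Over $R$, set $\Sigma=\Spec R$, $Y=Z=\PP^1_R$, and
$$
\sigma(t)=\zeta t\quad\text{and}\quad\pi(t)=t^p.
$$
In both cases, $G$ acts trivially on the fiber $Y_0$.

Paragraph~\ref{twist.say} gives an lc-trivial fibration $f\colon X=(E\times Y)/G\to Z$. It is flat since $X,Z$ are regular and all fibers are 1-dimensional. (Over $k$, the fibers of $X\to\Sigma$ are Atiyah's ruled surfaces over $E/G$, degenerating to the trivial one, as in \cite{Kol23}.)

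Let $K'$ be the function field of $Y$, and let $\omega$ be the invariant differential of $E$. Take any divisors $v'\mid v$, and let $\cO'$ be the integral closure of $\cO_v$ in $K'$. Then $(E\times\Spec\cO')/G$ is a proper model of the generic fiber over $\cO_v$, and $E\times\Spec\cO'$ is an \'etale cover of it. So this model and its reduced special fiber are regular. The special fiber has multiplicity $e(v'/v)$, and $\omega$ vanishes along it to order $d(v'/v)$. By \eqref{wt.eq},
\begin{equation}\label{ell.eq}
m(v)=\delta(v'/v)/e(v'/v).
\end{equation}
Over $K'$ we have the smooth model $E\times\Spec\cO_{v'}$, hence $m(v')=0$. If $v'$ is the divisor $Y_0$, then $m(v)>0$ by Paragraph~\ref{diff.say}, so \eqref{commute.eq} fails.

Finally, let $K_1/K$ be a finite extension of separable degree prime to $p$. Let $v$ be the divisor $Z_0$, and $K^{\rm sh}$ the fraction field of the strict henselization of $\cO_v$. Then $K'\otimes_KK^{\rm sh}$ is a cyclic field extension of $K^{\rm sh}$ of degree $p$. The algebra $K_1\otimes_KK^{\rm sh}$ is a product of fields, and one of them has separable degree prime to $p$ over $K^{\rm sh}$. The cyclic extension stays non-trivial over this factor. So $K_1$ has a divisor $v_1\mid v$ at which the inertia group of $K_1K'/K_1$ is $G$. The computation \eqref{ell.eq} applies to $K_1K'/K_1$, and \eqref{commute.eq} fails at $v_1$.
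\end{say}

\begin{say}{Construction of (\ref{main.b})}\label{conic.say}
With $\pi\colon Y\to Z$ as in Paragraph~\ref{ell.say}, set $X:=Y\times_\Sigma Z$, and let $f$ be the second projection. Let $\Gamma\subset X$ be the graph of $\pi$, and $H\subset X$ the preimage of the section at infinity of $Y$. Since $\Gamma$ is a section of the smooth morphism $X\to Y$, the divisor $\Gamma+H+X_0$ has simple normal crossings. Pick a rational number $1/p<c<2/p$, and set
$$
\Delta:=c\,\Gamma+(2-cp)H.
$$
Then $(X,\Delta)$ is klt and $K_X+\Delta$ has degree 0 on the fibers of the $\PP^1$-bundle $f$, so $f$ is lc-trivial. Since $\pi$ is separable, the geometric generic fiber is $\PP^1$ with $p+1$ distinct points of coefficient $<1$. Thus it is klt.

Let $x$ and $u$ be the fiber coordinates on the two factors, near $0\in\Sigma$. We can take $\omega$ to be a power of $(\pi(x)-u)^{-c}\,dx$. For the divisor $v=Z_0$, we get that $m(v)=\wt(X_0)=0$.

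Now pass to $K'=K(t)$, where $\pi(t)=u$, and let $v'=Y_0$. The roots of $\pi(x)-u$ are $\sigma^i(t)=t+\theta b_i$. Here $\theta=s$ and $b_i=i$ over $k$, while $\theta=(\zeta-1)t$ and $b_i=(\zeta^i-1)/(\zeta-1)$ over $R$. In both cases $v'(\theta)>0$. Substituting $x=t+\theta x'$ gives
$$
(\pi(x)-u)^{-c}\,dx=\theta^{1-cp}\textstyle\prod_i(x'-b_i)^{-c}\,dx'.
$$
So the special fiber of $\Spec\cO_{v'}[x']$ has weight $(1-cp)v'(\theta)<0$. Thus $m(v')<0$, and \eqref{commute.eq} fails.
\end{say}

Next we let $G$ act with an isolated fixed point.

\begin{proof}[Proof of Theorem~\ref{can.thm}]
Fix $b\geq 4$ prime to $p$. Let $C$ be the smooth, projective curve with affine equation $y^p-y=x^b$. Its genus is $(p-1)(b-1)/2\geq 2$. The group $G=\ZZ/p$ acts by $\sigma(y)=y+1$, with a single fixed point $\infty$. If $t$ is a local parameter there, then
$$
\sigma^i(t)=t+i\lambda t^{b+1}+\cdots\quad\text{for some }\lambda\in k^*.
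$$
Apply Paragraph~\ref{twist.say} to the diagonal action on $Y=C\times C$, with $A=E$. The quotient map $\pi\colon Y\to Z$ is \'etale outside $y_0=(\infty,\infty)$. So $K_Z$ is ample and $K_X\simq f^*K_Z$. Thus $K_X$ is semiample and $Z$ is the canonical model of $X$.

Let $v'$ be the divisor obtained by blowing up $y_0$, and $v$ the divisor of $K$ below it. With local parameters $t_1,t_2$ from the two factors, set $\tau=t_2/t_1$. Then $t_1$ is a uniformizer of $\cO_{v'}$, the residue field is $k(\tau)$, and
$$
\sigma^i(\tau)-\tau\equiv i\lambda\,\tau(\tau^b-1)\,t_1^b \pmod{t_1^{b+1}}.
$$
Hence, for $0<i<p$, the elements $\sigma^i(h)-h$ with $h\in\cO_{v'}$ generate the ideal $(t_1^b)$.

The extension $\cO_v\subset\cO_{v'}$ is finite of degree $p$. If $e(v'/v)=p$, then $\cO_{v'}=\cO_v[t_1]$, and the above ideal would be $(t_1^{b+1})$. So $e(v'/v)=1$, the residue extension has degree $p$, and $\cO_{v'}=\cO_v[h]$ for some $h$. The different is generated by $\prod_{0<i<p}(h-\sigma^i(h))$, thus $d(v'/v)=(p-1)b$. For every rational 2-form $\eta$ on $Z$, we obtain that
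\begin{equation}\label{discr.eq}
\ord_v\eta=\operatorname{mult}_{y_0}(\ddiv\pi^*\eta)+1-(p-1)b.
\tag{\ref{can.thm}.1}
\end{equation}
So the discrepancy of $v$ over $Z$ is $1-(p-1)b<-1$. Since $Z$ is $\QQ$-factorial, adding an effective boundary can only lower it.

A local parameter of $C/G$ vanishes to order $p$ at $\infty$. Hence there is a $G$-invariant, rational 1-form on $C$ whose order at $\infty$ is between $0$ and $p-1$. The product of two copies of it gives a section $\eta$ of $\omega_Z$ near $z:=\pi(y_0)$. By \eqref{discr.eq}, we have $\ord_v\eta\leq 1-(p-1)(b-2)<0$. So $z\in Z$ is not a rational singularity.

Finally, let $(Z_1,\Delta_1)$ be a projective, log canonical pair of general type whose canonical ring has a truncation in common with that of $X$. Then $Z_1$ is a surface. By \cite{Tan14}, it has a canonical model, which is a log canonical pair. Its underlying surface is $Z$, a contradiction.
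\end{proof}

\begin{rem}
For $p>5$, the surface $Z$ is not even universally homeomorphic to a klt surface. Indeed, its local \'etale fundamental group at $z$ is $\ZZ/p$. However, klt surface singularities are strongly $F$-regular for $p>5$ by \cite{Har}, so their local fundamental groups have order prime to $p$ by \cite{CST}.

Formula \eqref{discr.eq} also holds for $b=1$, when $C=\PP^1$. For $p\geq 5$, we get a smooth 3-fold with $-K_X$ semiample whose anticanonical model is not log canonical.
\end{rem}

\begin{say}{Relative cones}\label{cone.say}
Let $X$ be a smooth $k$-variety, $T$ a reduced, simple normal crossing divisor on it, and $f\colon X\to Z$ a projective morphism. Assume that $f_*\cO_X=\cO_Z$, $\dim X>\dim Z$, and $K_X+T\simq f^*L$. For a sufficiently $f$-ample line bundle $N$, set
$$
\widetilde W:=\Spec_X\textstyle\bigoplus_{i\geq 0}N^i
\quad\text{and}\quad
W:=\Spec_Z\textstyle\bigoplus_{i\geq 0}f_*N^i.
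$$
Then $W$ is normal and contains $Z$ as the closed subscheme of vertices. The natural map $h\colon\widetilde W\to W$ is projective. It is an isomorphism away from the zero section $X_0\cong X$, and it restricts to $f$ on $X_0$.

Let $\widetilde T\subset\widetilde W$ be the preimage of $T$, and set $\Delta_W:=h_*\widetilde T$. The divisor $K_{\widetilde W}+X_0+\widetilde T$ is linearly equivalent to the pull-back of $K_X+T$. Hence it is $\QQ$-linearly equivalent to the pull-back of $L$ along $\widetilde W\to W\to Z$. So $K_W+\Delta_W$ is $\QQ$-Cartier and
$$
K_{\widetilde W}+X_0+\widetilde T=h^*(K_W+\Delta_W).
$$
Thus $(W,\Delta_W)$ is log canonical, and its log canonical centers are the images of the strata of $X_0+\widetilde T$.

Assume that the intersection $T_{\min}$ of all the components of $T$ is non-empty and irreducible; if $T=0$, set $T_{\min}=X$. Then $f(T_{\min})\subset Z\subset W$ is the unique minimal log canonical center.
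\end{say}

\begin{proof}[Proof of Theorem~\ref{center.thm}]
For \eqref{center.a}, apply Paragraph~\ref{cone.say} to $X\to Z$ as in Theorem~\ref{can.thm}, with $T=0$.

For \eqref{center.c}, write $V'=\Spec S$ and $n=\dim V$. By \cite[Proposition~6.6]{Kol97}, there is a power $q$ of $p$ such that $k[V]$ contains the ring $S^q$ of $q$th powers. Choose $g_1,\dots,g_l\in S$ such that $k[V]=S^q[g_1,\dots,g_l]$. Set
$$
Y:=\Spec S[u_1,\dots,u_l]\quad\text{and}\quad Y_i:=(u_i=g_i)\subset Y.
$$
Then $\sum Y_i$ is a simple normal crossing divisor and $\bigcap_iY_i\cong V'$.

Choose $0\neq\phi\in S$ and $t_1,\dots,t_n\in S$ that give an \'etale map $\Spec S_\phi\to\bA^n$. Then $S_\phi$ is free over $S_\phi^q$, with basis the monomials of degree $<q$ in each $t_j$. Set $\psi:=\bigl(\phi^N\prod_i(u_i-g_i)\bigr)^q$. The rule
$$
\rho(t_j)=t_j+\psi\epsilon_j,\quad\text{where }\epsilon_j^q=0,
$$
defines an action of $G:=\alpha_q^n$ on $S_\phi[u]$ over $S_\phi^q[u]$. For $h\in S$ we have
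$$
\rho(h)=h+\textstyle\sum_{\nu\neq 0}h_\nu\,\psi^{|\nu|}\epsilon^\nu,
$$
where the $h_\nu\in S_\phi$ do not depend on $N$. Take $N$ so large that $\phi^Nh_\nu\in S$ for a finite set of generators $h$ of $S$. Then $G$ acts on $Y$, and the action is trivial modulo $\prod_i(u_i-g_i)$. In particular, each $Y_i$ is $G$-stable.

Where $\psi\neq 0$, the action is by translations, so all invariants lie in the fraction field of $S^q[u]$. This ring is normal and $S[u]$ is integral over it. Hence $Z=Y/G=\Spec S^q[u]$.

By \cite[Th\'eor\`eme~3.1.1]{BBM}, every finite, commutative $k$-group scheme embeds into an abelian variety. Choose $G\subset A$, and let $f\colon X\to Z$ be as in Paragraph~\ref{twist.say}. Set $T_i:=(A\times Y_i)/G$ and $T=\sum T_i$. After the flat base change $A\to A/G$, the pair $(X,T)$ becomes $A\times(Y,\sum Y_i)$, so $T$ has simple normal crossings. Since $qT_i=f^*(u_i^q=g_i^q)$, the divisor $K_X+T$ is $\QQ$-linearly equivalent to a pull-back from $Z$.

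The stratum $T_{\min}=(A\times\bigcap_iY_i)/G$ is irreducible. The coordinate ring of $f(T_{\min})$ is the image of the map $S^q[u]\to S$ given by $u_i\mapsto g_i$, and this is $k[V]$. So Paragraph~\ref{cone.say} gives \eqref{center.c}.

For \eqref{center.b}, take $S=k[t]$, $q=p$, $l=1$ and $g_1=t^a$. Then $G=\alpha_p$, and $A$ can be a supersingular elliptic curve. Thus $\dim X=3$ and $\dim W=4$.
\end{proof}

It remains to prove the lemmas used for Theorem~\ref{bc.thm}. We keep the notation of Paragraphs~\ref{wt.say}--\ref{diff.say}. That weights change by logarithmic differents is known in non-archimedean geometry; see \cite{CTT,Wae} for curves. Related discrepancy formulas for $\ZZ/p$-covers are in \cite{BP}.

\begin{lem}\label{bc.lem}
Let $K'/K$ be a finite Galois extension and $v'\mid v$ divisors. Then
$$
e(v'/v)\,m(v)-\delta(v'/v)\leq m(v')\leq e(v'/v)\,m(v).
$$
The second inequality also holds for every finite, separable extension.
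\end{lem}

In particular, if $v'\mid v_1\mid v$ in a tower of separable extensions, then
$$
m(v')\leq e(v'/v_1)\,m(v_1)\leq e(v'/v)\,m(v),
$$
so \eqref{commute.eq} for $v'\mid v$ implies \eqref{commute.eq} for $v_1\mid v$.

\begin{proof}
Let $K'/K$ be separable; we still set $\delta=d-e+1$. The generic fiber is geometrically integral, so $K'\otimes_KK(X)$ is a field. Every divisor $w'$ of it over $v'$ restricts to a divisor $w$ of $K(X)$ over $v$. Every $w\mid v$ arises this way: pass to the Galois closure, where the Galois group acts transitively on the extensions of $v$.

Set $a:=e(w'/v')$. Compute the relative dualizing sheaf of $\cO_{w'}/\cO_v$ in two ways, through $\cO_{v'}$ and through $\cO_w$. This gives
$$
\tfrac1r\ord_{w'}\omega+a\cdot d(v'/v)=e(w'/w)\cdot\tfrac1r\ord_w\omega+d(w'/w).
$$
Since $a\cdot e(v'/v)=e(w'/w)\,e(w/v)$, it can be rewritten as
\begin{equation}\label{wt.bc.eq}
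\wt(w')=e(v'/v)\wt(w)+\tfrac1a\,\delta(w'/w)-\delta(v'/v).
\end{equation}
So it is enough to show that $0\leq\delta(w'/w)\leq a\cdot\delta(v'/v)$.

Let $F\subset F'$ be the completions at $v,v'$, and $\Lambda\subset\Lambda'$ the completions at $w,w'$. The proof of \eqref{trace.eq} works for any separable extension, with the trace of the completions in place of $\Tr_H$. In particular, $\delta(w'/w)\geq 0$.

The field $\Lambda'$ is a factor of $F'\otimes_F\Lambda$. Assume first that $K'/K$ is Galois. The stabilizer $H_1$ of $w'$ is contained in the stabilizer $H$ of $v'$. For $x\in K'$, the element $\Tr_Hx$ is a sum of $H$-translates of $\Tr_{H_1}x$, so $v'(\Tr_{H_1}x)\leq v'(\Tr_Hx)$. Thus
$$
\delta(w'/w)\leq a\bigl(v'(\Tr_{H_1}x)-v'(x)\bigr)\leq a\bigl(v'(\Tr_Hx)-v'(x)\bigr),
$$
and we minimize over $x$. This proves both inequalities in the Galois case.

For the second inequality in general, we only need one $w'$ over the given $w$ and $v'$ with $\delta(w'/w)\leq a\cdot\delta(v'/v)$. Such $w'$ correspond to the factors $\Lambda'$ of $F'\otimes_F\Lambda$. Choose $x\in F'$ that attains the minimum in \eqref{trace.eq}. Since $\Tr_{F'/F}x=\sum_{\Lambda'}\Tr_{\Lambda'/\Lambda}x$, some summand has valuation at most that of the sum. The corresponding $w'$ works.
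\end{proof}

\begin{lem}\label{usc.lem}
Let $Y$ be a normal variety with function field $K'$, $D\subset Y$ a prime divisor, and $w'$ a divisor of $K'\otimes_KK(X)$ over $D$. Then there is a dense, open $U\subset D$, contained in the regular locus of $Y$, such that $m(v_1)\leq\wt(w')$ for every divisor $v_1$ of $K'$ that is centered at a point of $U$ and satisfies $v_1(D)=1$.
\end{lem}

\begin{proof}
We may assume that $Y$ is regular and $D=(s=0)$. Spread out $\cO_{w'}$ to a flat, finite type morphism $g\colon X^\circ\to Y$ with $X^\circ$ regular. After shrinking $X^\circ$, we may assume that $w'$ is the divisor $(\xi=0)$, and
$$
s=(\text{unit})\cdot\xi^a,\qquad\omega=(\text{unit})\cdot\xi^{r\kappa}\,\theta^r,
$$
where $\theta$ generates $\omega_{X^\circ/Y}$. Thus $\wt(w')=(1+\kappa)/a-1$. Set $U:=g(X^\circ)\cap D$.

Given $v_1$, set $X_1:=X^\circ\times_Y\Spec\cO_{v_1}$. It is a flat, local complete intersection over $\cO_{v_1}$ with the same generic fiber as $g$, hence integral. Its special fiber is not empty, and $\theta$ generates its dualizing sheaf.

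Let $w_1$ be a component of the special fiber of the normalization of $X_1$. The dualizing sheaf of the normalization is contained in that of $X_1$, so $\ord_{w_1}\theta\leq 0$. Set $b:=w_1(\xi)$. Since $v_1(s)=1$, we have $e(w_1/v_1)=w_1(s)=ab$; in particular, $b\geq 1$. Therefore
$$
m(v_1)\leq\wt(w_1)\leq\frac{1+\kappa b}{ab}-1\leq\frac{1+\kappa}{a}-1=\wt(w').\qedhere
$$
\end{proof}

The assumption $\dim Z\geq 2$ enters only through the last lemma.

\begin{lem}\label{free.lem}
Let a finite group $G$ act faithfully on a normal, projective variety $Y$ over $k$ or $R$, with $\dim Y\geq 2$. Let $D\subset Y$ be a prime divisor of residue characteristic $p$. Then there is an $n\geq 1$ with the following property. At every general closed point $y\in D$, there are regular parameters $s,\phi_y,\dots$ such that $D=(s=0)$ and the monomial valuation $v_y$ with weights $(1,n,1,\dots,1)$ has trivial stabilizer in $G$.
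\end{lem}

\begin{proof}
Since $D$ is a positive-dimensional $k$-variety, there is a $\phi_0\in\cO_{Y,D}$ whose restriction to $D$ has non-zero differential. Let $\theta$ be a primitive element for $K(Y)/K(Y)^G$, and let $0\neq g\in K(Y)^G$ vanish along $D$. For $N\gg 1$, the function $\phi:=\phi_0+g^N\theta$ has the same restriction to $D$ as $\phi_0$, and $\sigma(\phi)\neq\phi$ for every $1\neq\sigma\in G$. Let $n_\sigma$ be the order of $\sigma(\phi)-\phi$ along $D$, and choose $n\geq 1$ larger than all the $n_\sigma$.

Let $s$ be a local equation of $D$. At a general closed point $y\in D$, both $Y$ and $D$ are regular, and $\sigma(\phi)-\phi=(\text{unit})\cdot s^{n_\sigma}$ for all $\sigma\neq 1$. Let $c_y$ be a constant, in $k$ or in $R$, with residue $\phi(y)$. Set $\phi_y:=\phi-c_y$. For general $y$, the functions $s,\phi_y$ are part of a regular system of parameters. For $\sigma\neq 1$ we get
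$$
v_y\bigl(\sigma(\phi_y)\bigr)=v_y\bigl(\phi_y+(\sigma(\phi)-\phi)\bigr)=n_\sigma\neq n=v_y(\phi_y),
$$
so $\sigma$ does not fix $v_y$.
\end{proof}

\begin{thebibliography}{BFMT25}

\bibitem[Amb04]{Amb04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

\bibitem[Amb05]{Amb05} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005), 385--403.

\bibitem[ABP23]{ABP} E.~Arvidsson, F.~Bernasconi and Zs.~Patakfalvi, \emph{On the properness of the moduli space of stable surfaces over $\ZZ[1/30]$}, arXiv:2302.05651.

\bibitem[AP23]{AP} E.~Arvidsson and Q.~Posva, \emph{Normality of minimal log canonical centers of threefolds in mixed and positive characteristic}, arXiv:2302.07329.

\bibitem[BFMT25]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, preprint, 2025.

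\bibitem[Ben23]{Ben} M.~Benozzo, \emph{On the canonical bundle formula in positive characteristic}, arXiv:2305.19841.

\bibitem[BP26]{BP} M.~Benozzo and Q.~Posva, \emph{Base-change of locally stable families in positive characteristic}, arXiv:2607.22106.

\bibitem[Ber18]{Ber} F.~Bernasconi, \emph{Non-normal purely log terminal centres in characteristic $p\geq 3$}, arXiv:1802.04896.

\bibitem[BBM82]{BBM} P.~Berthelot, L.~Breen and W.~Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem[Bri20]{Bri} I.~Brivio, \emph{Invariance of plurigenera fails in positive and mixed characteristic}, preprint, 2020.

\bibitem[CST18]{CST} J.~Carvajal-Rojas, K.~Schwede and K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 993--1016.

\bibitem[CT16]{CT} P.~Cascini and H.~Tanaka, \emph{Purely log terminal threefolds with non-normal centres in characteristic two}, arXiv:1607.08590.

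\bibitem[CTX15]{CTX} P.~Cascini, H.~Tanaka and C.~Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 1239--1272.

\bibitem[CTT14]{CTT} A.~Cohen, M.~Temkin and D.~Trushin, \emph{Morphisms of Berkovich curves and the different function}, arXiv:1408.2949.

\bibitem[DH15]{DH} O.~Das and C.~D.~Hacon, \emph{On the adjunction formula for $3$-folds in characteristic $p>5$}, arXiv:1505.05903.

\bibitem[DS17]{DS} O.~Das and K.~Schwede, \emph{The $F$-different and a canonical bundle formula}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017), 1173--1205.

\bibitem[FG12]{FG12} O.~Fujino and Y.~Gongyo, \emph{On canonical bundle formulas and subadjunctions}, Michigan Math. J. \textbf{61} (2012), 255--264.

\bibitem[FG14]{FG14} O.~Fujino and Y.~Gongyo, \emph{On the moduli b-divisors of lc-trivial fibrations}, Ann. Inst. Fourier \textbf{64} (2014), 1721--1735.

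\bibitem[FM00]{FM} O.~Fujino and S.~Mori, \emph{A canonical bundle formula}, J. Differential Geom. \textbf{56} (2000), 167--188.

\bibitem[Har98]{Har} N.~Hara, \emph{Classification of two-dimensional $F$-regular and $F$-pure singularities}, Adv. Math. \textbf{133} (1998), 33--53.

\bibitem[Hyo87]{Hyo} O.~Hyodo, \emph{Wild ramification in the imperfect residue field case}, Adv. Stud. Pure Math. \textbf{12} (1987), 287--314.

\bibitem[IS12]{IS} H.~Ito and S.~Schr\"oer, \emph{Wildly ramified actions and surfaces of general type arising from Artin--Schreier curves}, in: Geometry and Arithmetic, Eur. Math. Soc., 2012.

\bibitem[Jia25]{Jia} X.~Jiang, \emph{On the canonical bundle formula and effective birationality for Fano varieties in char $p>0$}, arXiv:2501.12041.

\bibitem[KU85]{KU} T.~Katsura and K.~Ueno, \emph{On elliptic surfaces in characteristic $p$}, Math. Ann. \textbf{272} (1985), 291--330.

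\bibitem[Kaw98]{Kaw} Y.~Kawamata, \emph{Subadjunction of log canonical divisors II}, Amer. J. Math. \textbf{120} (1998), 893--899.

\bibitem[Kol97]{Kol97} J.~Koll\'ar, \emph{Quotient spaces modulo algebraic groups}, Ann. of Math. \textbf{145} (1997), 33--79.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[Kol23]{Kol23} J.~Koll\'ar, \emph{Families of stable 3-folds in positive characteristic}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023), Article 6.

\bibitem[Lor18]{Lor} D.~Lorenzini, \emph{Wild quotients of products of curves}, Eur. J. Math. \textbf{4} (2018), 525--554.

\bibitem[MN12]{MN} M.~Musta\c{t}\u{a} and J.~Nicaise, \emph{Weight functions on non-archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, arXiv:1212.6328.

\bibitem[PS09]{PS} Yu.~G.~Prokhorov and V.~V.~Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009), 151--199.

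\bibitem[Ser79]{Ser} J.-P.~Serre, \emph{Local fields}, Graduate Texts in Math. 67, Springer, 1979.

\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem[Tan14]{Tan14} H.~Tanaka, \emph{Minimal models and abundance for positive characteristic log surfaces}, Nagoya Math. J. \textbf{216} (2014), 1--70.

\bibitem[Tan20]{Tan20} H.~Tanaka, \emph{Pathologies on Mori fibre spaces in positive characteristic}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{20} (2020), 1113--1134.

\bibitem[Wae25]{Wae} A.~Waeterschoot, \emph{The different for base change of arithmetic curves}, arXiv:2504.16543.

\bibitem[Wit17]{Wit} J.~Witaszek, \emph{On the canonical bundle formula and log abundance in positive characteristic}, arXiv:1711.04380.

\end{thebibliography}

\end{document}
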